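\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{other}{Theorem}
\renewcommand{\theother}{\Alph{other}}
\theoremstyle{definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Grothendieck's theorem and polydisc algebras]
{Failure of Grothendieck's theorem and of cotype $2$ for polydisc algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bourgain proved that the dual of the disc algebra has cotype $2$ and satisfies Grothendieck's theorem. It is an old problem whether the same is true for the polydisc algebras $A(\D^n)$.

We show that both statements are false for every $n\ge6$, for $A(\D^n)$ as well as for $H^\infty(\D^n)$. The duals of these spaces do not even have the Orlicz property. The proof rests on lacunary frequencies and on Fournier's construction of bounded functions with prescribed coefficients.
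\end{abstract}

\maketitle

\section{Introduction and main results}\label{intro}

We write $\D$ for the open unit disc, $\T$ for its boundary and $\sigma$ for the normalized Haar measure of any torus. The space $H^\infty(\D^n)$ is formed by the bounded analytic functions in the polydisc $\D^n$, with the supremum norm $\|\cdot\|_\infty$. Those which extend continuously to the closed polydisc form the polydisc algebra $A(\D^n)$. Taking boundary values, $H^\infty(\D^n)$ becomes the space of all $f\in L^\infty(\T^n)$ whose Fourier coefficients $\hat f(k)$ vanish outside
$$\Z_+^n=\{k\in\Z^n: k_1,\dots,k_n\ge0\}.$$
It is the dual of a quotient of $L^1(\T^n)$, which we denote by $H^\infty(\D^n)_*$.

Let $\{r_k\}$ be the Rademacher functions. A Banach space $X$ has \emph{cotype $2$} if there is a constant $C$ such that
$$\Big(\sum_k\|x_k\|^2\Big)^{1/2}\le C\int_0^1\Big\|\sum_kr_k(t)x_k\Big\|\,dt$$
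for all finite families $\{x_k\}\subset X$. This implies the \emph{Orlicz property}: $\sum\|x_k\|^2<\infty$ whenever $\sum x_k$ converges unconditionally. An operator $v$ defined on $X$ is \emph{absolutely summing} if, for all finite families,
$$\sum_k\|vx_k\|\le C\sup_{|c_k|\le1}\Big\|\sum_kc_kx_k\Big\|.$$
The least such $C$ is $\pi_1(v)$. One says that $X$ \emph{satisfies Grothendieck's theorem} if every bounded operator from $X$ to $\ell^2$ is absolutely summing. We refer to \cite{DJT,Pi} for these notions.

The dual of a $C(K)$ space has all these properties. In spite of the many differences between $C(\T)$ and the disc algebra, Bourgain \cite{B1,B2} proved the following.

\begin{other}\label{bourgain}
The space $A(\D)^*$ has cotype $2$ and satisfies Grothendieck's theorem. Every bounded bilinear form on $A(\D)\times A(\D)$ has a bounded extension to $C(\T)\times C(\T)$.
\end{other}

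Whether Theorem~\ref{bourgain} is valid in several variables has been an open problem since then (see, e.g., the survey \cite{Pi}). There is evidence on both sides. The polydisc algebras have the Dunford--Pettis property \cite{B3}. In the bidisc, every square summable family is majorized by the Taylor coefficients of a function in $A(\D^2)$ \cite{Ki}, and the real interpolation of Hardy spaces extends up to $H^\infty$ \cite{KX}. On the other hand, the algebras $A(\D^n)$ are mutually non-isomorphic \cite{MP,B4}. As far as we know, none of the assertions of Theorem~\ref{bourgain} had been proved or disproved for any $n\ge2$. Our main result is that all of them fail from dimension six on.

\begin{theorem}\label{main}
Let $n\ge6$ and let $X$ be any of the spaces $A(\D^n)^*$, $H^\infty(\D^n)^*$ and $H^\infty(\D^n)_*$. Then:
\begin{itemize}
\item[(i)] $X$ does not have the Orlicz property. Hence it does not have cotype $2$.
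\item[(ii)] $X$ does not satisfy Grothendieck's theorem.
\item[(iii)] There is a bounded operator from $A(\D^n)$ to $\ell^1$ which does not factor through a Hilbert space.
\item[(iv)] There is a bounded bilinear form on $A(\D^n)\times A(\D^n)$ with no bounded extension to $C(\T^n)\times C(\T^n)$.
\end{itemize}
\end{theorem}

The four parts come from a single finite-dimensional estimate.

\begin{theorem}\label{quant}
Let $n\ge6$ and $N\ge16$. There are analytic polynomials $f_1,\dots,f_N$ with $\|f_l\|_\infty\le1$, and functionals $x_1,\dots,x_N$, each a finite linear combination of Taylor coefficients, such that $x_k(f_l)=\delta_{kl}$ and
\begin{equation}\label{eq:quant}
\sum_{l=1}^N|x_l(f)|\le140\Big(\frac N{\log\log N}\Big)^{1/2}\|f\|_\infty,\qquad f\in H^\infty(\D^n).
\end{equation}
\end{theorem}

We shall make use of a construction of Fournier \cite{F1}. Given $\{u_k\}\in\ell^2$ and positive integers with $\lambda_{k+1}>2\lambda_k$, it produces $\Psi\in H^\infty(\D)$ with $\hat\Psi(\lambda_k)=u_k$. Chatzifountas, Girela and Pel\'aez \cite[Proposition~2]{CGP} noticed that it also controls blocks: the part of $\Psi$ with frequencies in $(\lambda_{k-1},\lambda_k]$ is bounded by $C|u_k|$. They used this fact, together with lacunary series and random signs, to study multipliers.

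The construction can be carried out pointwise when the $u_k$ are bounded functions with $\sum\|u_k\|_\infty^2<\infty$. However, it involves the conjugates $\overline{u_k}$, so it destroys analyticity in the additional variables. Our next result says that no other construction can avoid this.

\begin{theorem}\label{interp}
Let $n\ge6$. There are analytic polynomials $g_1,g_2,\dots$ in $n$ variables, with $\sum\|g_k\|_\infty^2<\infty$, having the following property. If $0\le\lambda_1<\lambda_2<\cdots$ are integers, then no function $\Psi(w,z)=\sum_{\nu\ge0}a_\nu(z)w^\nu$ in $H^\infty(\D^{n+1})$ satisfies $a_{\lambda_k}=g_k$ for all $k$.
\end{theorem}

The proof of Theorem~\ref{quant} involves block estimates resembling that of \cite{CGP}. Fournier's construction controls the blocks of any one prescribed length. In Section~\ref{scales} we prove that blocks of many different lengths cannot be controlled at the same time. In Section~\ref{six} we choose lacunary frequencies in $\Z^6$ in such a way that every bounded analytic function does satisfy the block estimates for all lengths. The theorems are deduced in Section~\ref{proofs}.

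The argument uses all six variables, and the following question remains open.

\begin{question}
Does Theorem~\ref{bourgain} hold for $A(\D^n)$ when $2\le n\le5$? Does $A(\D^n)^*$ have some finite cotype when $n\ge6$?
\end{question}

\section{Preliminary results}\label{prelim}

Lacunarity will be used through the following fact.

\begin{lemma}\label{digits}
Let $b\ge2$ and $a_0,\dots,a_R$ be integers with $|a_r|<b$ for all $r$ and $a_R\ne0$. Then $\sum_{r=0}^Ra_rb^r$ is not zero and has the sign of $a_R$.
\end{lemma}

\begin{proof}
We have $\big|\sum_{r<R}a_rb^r\big|\le b^R-1$.
\end{proof}

For $L\ge1$, the Fej\'er kernel $F_L(w)=\sum_{|r|<L}(1-|r|/L)w^r$ is non-negative on $\T$ and $F_L(1)=L$. Put
$$\tau_j=e^{2\pi ij/L},\qquad p_j(w)=\tfrac1LF_L(w\overline{\tau_j}),\qquad 1\le j\le L.$$
Since $\sum_j\tau_j^r=0$ for $0<|r|<L$, we have on $\T$
\begin{equation}\label{partition}
p_j\ge0,\qquad\sum_{j=1}^Lp_j=1,\qquad p_j(\tau_k)=\delta_{jk}.
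\end{equation}

Let us now write Fournier's recursion with independent variables $\xi_1,\dots,\xi_L\in\T$ in place of lacunary powers of one variable. Given $u_1,\dots,u_L\in\C$ and $\varepsilon=\pm1$, set $\phi_0=0$, $h_0=1$ and
\begin{equation}\label{recursion}
\phi_k=\phi_{k-1}+u_k\xi_kh_{k-1},\qquad h_k=h_{k-1}-\varepsilon\,\overline{u_k\xi_k}\,\phi_{k-1}.
\end{equation}
The identity $|b-\varepsilon\bar va|^2+\varepsilon|a+vb|^2=(1+\varepsilon|v|^2)(|b|^2+\varepsilon|a|^2)$ gives
\begin{equation}\label{energy}
|h_k|^2+\varepsilon|\phi_k|^2=\prod_{l\le k}(1+\varepsilon|u_l|^2).
\end{equation}

We call a trigonometric polynomial $V(\xi)=\sum_\alpha\hat V(\alpha)\xi^\alpha$ on $\T^L$ a \emph{Fournier polynomial} if, whenever $\hat V(\alpha)\neq0$, the entries of $\alpha$ add up to $1$ and the last non-zero entry of $\alpha$ is positive. We let $c_l(V)$ be the coefficient of the monomial $\xi_l$ in $V$. The function $\phi_L$ is a Fournier polynomial with $c_l(\phi_L)=u_l$.

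The choice $\varepsilon=1$ is the one in \cite{F1,CGP}. The choice $\varepsilon=-1$ gives a form of Paley's inequality. This way of proving it also goes back to Fournier \cite{F2}, and we give the details in the form we need.

\begin{proposition}\label{paley}
If $V$ is a Fournier polynomial in $L$ variables, then
$$\sum_{l=1}^L|c_l(V)|\le3\sqrt L\,\|V\|_1.$$
\end{proposition}

\begin{proof}
Choose $u_l$ with $|u_l|=(2L)^{-1/2}$ and $c_l(V)\overline{u_l}\ge0$, and use \eqref{recursion} with $\varepsilon=-1$. By \eqref{energy}, $|\phi_k|<|h_k|$. Thus $\psi_k=\phi_k/h_k$ is a continuous function of $\xi_1,\dots,\xi_k$ with $|\psi_k|<1$, and
$$\psi_k=\frac{\psi_{k-1}+u_k\xi_k}{1+\overline{u_k\xi_k}\,\psi_{k-1}}
=u_k\xi_k+(1-|u_k|^2)\sum_{r=0}^\infty\big(-\overline{u_k\xi_k}\big)^r\psi_{k-1}^{\,r+1}.$$
So the only term of $\psi_k$ containing a positive power of $\xi_k$ is $u_k\xi_k$, and the mean of $\psi_k$ with respect to $\xi_k$ is $(1-|u_k|^2)\psi_{k-1}$.

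Suppose that the last non-zero entry of $\alpha$ is $\alpha_l>0$. It follows that $\hat\psi_L(\alpha)=0$ unless $\xi^\alpha=\xi_l$. In that case $\hat\psi_L(\alpha)=b_lu_l$, where $b_l=\prod_{k>l}(1-|u_k|^2)\ge\frac12$. Consequently,
$$\|V\|_1\ge\Big|\int V\overline{\psi_L}\,d\sigma\Big|=\sum_lb_l\,c_l(V)\overline{u_l}\ge\frac1{2\sqrt{2L}}\sum_l|c_l(V)|.\qedhere$$
\end{proof}

For part (iv) of Theorem~\ref{main} we shall also need Grothendieck's inequality (see \cite{Pi}).

\begin{other}\label{GT}
There is an absolute constant $K_G$ such that, for every compact space $S$, every bounded bilinear form $\Phi$ on $C(S)\times C(S)$ and all finite families $\{f_l\},\{g_l\}\subset C(S)$,
$$\Big|\sum_l\Phi(f_l,g_l)\Big|\le K_G\|\Phi\|\,\Big\|\sum_l|f_l|^2\Big\|_\infty^{1/2}\Big\|\sum_l|g_l|^2\Big\|_\infty^{1/2}.$$
\end{other}

\section{Block estimates at several scales}\label{scales}

By an interval we mean a set of consecutive integers. If $V$ is a Fournier polynomial on $\T^L$ and $I\subset\{1,\dots,L\}$ is an interval, the \emph{block} $V_I$ is the sum of those terms of $V$ which involve only the variables $\xi_l$, $l\in I$. It is a Fournier polynomial in these variables.

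Any one partition $\cP$ of $\{1,\dots,L\}$ into intervals can be handled by Fournier's construction. Apply \eqref{recursion} in each $I\in\cP$ with $\varepsilon=1$ and $u_l=|I|^{-1/2}$, multiply the result by $|I|^{1/2}$, and add. By \eqref{energy}, we obtain a Fournier polynomial $V$ with
$$c_l(V)=1\ \text{ for all }l,\qquad\sum_{I\in\cP}\|V_I\|_\infty^2\le eL.$$
The next result, with $M=1$, shows that such a bound cannot hold for many partitions at once. The reason is that each scale requires new non-linear terms, which are orthogonal to the previous ones.

\begin{proposition}\label{multi}
Let $q\ge2$ be an integer, let $m=2^q$ and let $L$ be a multiple of $q^m$. For $0\le k\le m$, let $\cP_k$ be the partition of $\{1,\dots,L\}$ into intervals of length $q^k$. Suppose that $V^1,\dots,V^M$ are Fournier polynomials on $\T^L$ with
\begin{equation}\label{hyp}
\sum_{j=1}^M\sum_{I\in\cP_k}\|V^j_I\|_\infty^2\le K^2,\qquad0\le k\le m.
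\end{equation}
Then
$$\sum_{j=1}^M\sum_{l=1}^L|c_l(V^j)|\le12K\Big(\frac{ML}q\Big)^{1/2}.$$
\end{proposition}

\begin{proof}
Set $E_k=\sum_j\sum_{I\in\cP_k}\|V^j_I\|_2^2$, so that $0\le E_k\le K^2$. An interval $I\in\cP_{k+1}$ is the union of $q$ intervals $J\in\cP_k$, and we write
$$V^j_I=\sum_{J\subset I}V^j_J+R^j_I.$$
There are no constant terms, so the summands on the right have disjoint spectra. Hence $E_{k+1}-E_k=\sum_j\sum_{I\in\cP_{k+1}}\|R^j_I\|_2^2$. These $m$ differences add up to at most $K^2$, so we can fix $k<m$ such that
\begin{equation}\label{small}
\sum_j\sum_{I\in\cP_{k+1}}\|R_I^j\|_2^2\le\frac{K^2}m.
\end{equation}

Now fix $j$ and $I\in\cP_{k+1}$, and omit the index $j$. We use a Riesz product, as in the proof of Sidon's theorem \cite{Zy}. Let $U_J=V_J/|V_J|$, with $U_J=0$ where $V_J=0$. For $t\in\T$ we have $V_J(t\xi)=tV_J(\xi)$ and $U_J(t\xi)=tU_J(\xi)$. Therefore $V_J$, $U_J$ and $V_JU_J$ have mean zero. The factors of
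$$P=\prod_{J\subset I}(1+\re U_J)$$
are non-negative and depend on disjoint sets of variables. Thus
$$\|P\|_1=1,\qquad\|P\|_2^2\le2^q=m,\qquad\int V_JP\,d\sigma=\tfrac12\|V_J\|_1.$$
Integrating $V_I-R_I$ against $P$, we get
$$\tfrac12\sum_{J\subset I}\|V_J\|_1\le\|V_I\|_\infty+\sqrt m\,\|R_I\|_2.$$
We sum this over the $MLq^{-k-1}$ pairs $(j,I)$. The Cauchy--Schwarz inequality, \eqref{hyp} and \eqref{small} give
$$\sum_j\sum_{J\in\cP_k}\|V^j_J\|_1\le4K\,(MLq^{-k-1})^{1/2}.$$
By Proposition~\ref{paley}, $\sum_{l\in J}|c_l(V^j)|\le3q^{k/2}\|V^j_J\|_1$ for each $J\in\cP_k$, and the result follows.
\end{proof}

\section{Lacunary frequencies in six variables}\label{six}

In this section $L\ge2$ is fixed, $B=4L^2$ and $Q=B^{2L+1}$. We consider the torus $\T^{L^2+L}$, with points $\omega=(\xi,\theta)$, where $\xi=(\xi_{jl})_{j,l=1}^L$ and $\theta=(\theta_l)_{l=1}^L$. Its characters are $\omega^\gamma=\xi^\alpha\theta^\beta$, where $\gamma=(\alpha,\beta)$ consists of an $L\times L$ integer matrix $\alpha$ and a vector $\beta\in\Z^L$. The index $j$ labels rows and $l$ labels columns. Put
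$$s_l=\sum_j\alpha_{jl},\qquad d_j=\sum_l\alpha_{jl},\qquad w_j=\sum_l\alpha_{jl}B^{2l},$$
and define
\begin{align*}
\Lambda_1(\gamma)&=\sum_l\big(s_lB^{2l}+\beta_lB^{2l-1}\big),\\
\Lambda_2(\gamma)&=\sum_l\big(s_lB^{2l}-\beta_lB^{2l-1}\big),\\
\Lambda_3(\gamma)&=\sum_j\big(d_jQ^{2j}-w_jQ^{2j-1}\big).
\end{align*}
Let $\gamma^*$ be the reflection of $\gamma$, given by $\alpha^*_{jl}=\alpha_{L+1-j,L+1-l}$ and $\beta^*_l=\beta_{L+1-l}$. Then
$$\Lambda(\gamma)=\big(\Lambda_1(\gamma),\Lambda_2(\gamma),\Lambda_3(\gamma),\Lambda_1(\gamma^*),\Lambda_2(\gamma^*),\Lambda_3(\gamma^*)\big)$$
defines a homomorphism from $\Z^{L^2+L}$ to $\Z^6$.

Let $\Gamma$ be the set of those $\gamma$ whose entries are all less than $2L$ in modulus. If $\gamma\in\Gamma-\Gamma$, then $|s_l|,|\beta_l|,|d_j|<B$ and $|w_j|<Q$. So Lemma~\ref{digits} applies to $\Lambda_1$, $\Lambda_2$ and $w_j$ with base $B$, and to $\Lambda_3$ with base $Q$. If such a $\gamma$ has $\Lambda(\gamma)=0$, then $\Lambda_3(\gamma)=0$ gives $w_j=0$ for all $j$, hence $\alpha=0$, and then $\Lambda_1(\gamma)=0$ gives $\beta=0$. Thus
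\begin{equation}\label{inj}
\Lambda\text{ is one-to-one on }\Gamma.
\end{equation}

We say that $\gamma$ is \emph{admissible} if $\gamma\in\Gamma$ and $\Lambda(\gamma)\in\Z_+^6$. Note that $\gamma^*$ is admissible whenever $\gamma$ is. A \emph{staircase} is a family of pairs $(j_a,I_a)$, $1\le a\le p$, where $1\le j_1<\dots<j_p\le L$ and $I_1,\dots,I_p$ are disjoint intervals in $\{1,\dots,L\}$, listed from left to right. The next lemma is the reason for our choice of $\Lambda$.

\begin{lemma}\label{support}
Let $\{(j_b,I_b)\}_{b=1}^p$ be a staircase and let $1\le a\le p$. Suppose that $\gamma=(\alpha,\beta)$ is admissible, that $\alpha$ is supported in $\bigcup_b\{j_b\}\times I_b$, and that $d_{j_a}=1$ and $d_{j_b}=0$ for $b\ne a$. Then:
\begin{itemize}
\item[(i)] $\alpha$ is supported in $\{j_a\}\times I_a$ and $\beta$ is supported in $I_a$.
\item[(ii)] The last non-zero entry in row $j_a$ of $\alpha$ is positive.
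\end{itemize}
\end{lemma}

\begin{proof}
Each column of $\alpha$ has at most one non-zero entry, so column $l$ vanishes if and only if $s_l=0$. Let $l$ be the largest index with $(s_l,\beta_l)\ne(0,0)$. If $s_l=0$, Lemma~\ref{digits} shows that $\Lambda_1(\gamma)$ and $\Lambda_2(\gamma)$ are non-zero and have opposite signs, which is impossible. Hence $s_l\ne0$, and $\Lambda_1(\gamma)\ge0$ forces $s_l>0$.

Therefore $l\in I_b$ and $\alpha_{j_bl}>0$ for some $b$. Since $d_{j_a}=1$, we have $b\ge a$. The entry $\alpha_{j_bl}$ is the last non-zero one in its row, so $w_{j_b}>0$. The rows $j>j_b$ of $\alpha$ vanish, because their entries could only lie in columns to the right of $l$.

If $b>a$, then $d_{j_b}=0$, and the leading digit of $\Lambda_3(\gamma)$ in base $Q$ is $-w_{j_b}<0$. This contradicts $\Lambda_3(\gamma)\ge0$. So $b=a$. This proves (ii), and also that $\alpha$ and $\beta$ vanish to the right of $I_a$.

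The reflection of a staircase is a staircase. Applying what we have just proved to $\gamma^*$, we see that $\alpha$ and $\beta$ also vanish to the left of $I_a$. This gives (i).
\end{proof}

Next we transfer functions from $\T^6$ to $\T^{L^2+L}$ by the classical device of a Riesz product (compare \cite{Me}). Let $\nu$ run over the $L^2+L$ coordinates, let $e_\nu$ be the corresponding unit vectors, and put
$$\kappa(\gamma)=\prod_\nu\Big(1-\frac{|\gamma_\nu|}{2L}\Big),\qquad\gamma\in\Gamma.$$
For $f\in H^\infty(\D^6)$ define
\begin{equation}\label{transfer}
\tilde f(\omega)=\int_{\T^6}f(z)\prod_\nu F_{2L}\big(\omega_\nu z^{-\Lambda(e_\nu)}\big)\,d\sigma(z)
=\sum_{\gamma\text{ admissible}}\kappa(\gamma)\hat f(\Lambda(\gamma))\,\omega^\gamma.
\end{equation}
The kernel is non-negative and, by \eqref{inj}, its integral with respect to $z$ is $1$. Hence
\begin{equation}\label{contr}
\|\tilde f\|_\infty\le\|f\|_\infty.
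\end{equation}

For $1\le j\le L$ we define a polynomial on $\T^L$ by
\begin{equation}\label{Vj}
V^j(\zeta)=\sum_\gamma\kappa(\gamma)\hat f(\Lambda(\gamma))\,\tau_j^{\beta_1+\dots+\beta_L}\,\zeta_1^{\alpha_{j1}}\cdots\zeta_L^{\alpha_{jL}}.
\end{equation}
Here the sum is taken over the admissible $\gamma=(\alpha,\beta)$ such that $\alpha$ vanishes outside row $j$ and $d_j=1$. In other words, we keep the part of $\tilde f$ which has degree one in row $j$ and involves no other row, and we set every $\theta_l$ equal to $\tau_j$. By Lemma~\ref{support}\,(ii), with $p=1$, each $V^j$ is a Fournier polynomial.

\begin{proposition}\label{blocks}
Let $f\in H^\infty(\D^6)$ and let $V^1,\dots,V^L$ be given by \eqref{Vj}.
\begin{itemize}
\item[(i)] For every staircase $\{(j_a,I_a)\}_{a=1}^p$,
$$\sum_{a=1}^p\|V^{j_a}_{I_a}\|_\infty^2\le\|f\|_\infty^2.$$
\item[(ii)] For every partition $\cP$ of $\{1,\dots,L\}$ into intervals,
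$$\sum_{j=1}^L\sum_{I\in\cP}\|V^j_I\|_\infty^2\le2L\|f\|_\infty^2.$$
\end{itemize}
\end{proposition}

\begin{proof}
(i) Choose a point $\zeta^a\in\T^{I_a}$ at which $|V^{j_a}_{I_a}|$ attains its maximum. Given $t=(t_1,\dots,t_p)\in\T^p$, substitute in $\tilde f$
$$\xi_{j_al}=t_a\zeta^a_l,\qquad\theta_l=\tau_{j_a}\qquad(l\in I_a,\ 1\le a\le p).$$
Set the remaining $\theta_l$ equal to $1$, and integrate with respect to the remaining $\xi_{jl}$. We obtain a trigonometric polynomial $H(t)$, and $\|H\|_\infty\le\|f\|_\infty$ by \eqref{contr}.

The terms of \eqref{transfer} which contribute to the coefficient of the monomial $t_a$ in $H$ are those for which $\gamma$ satisfies the hypotheses of Lemma~\ref{support}. By that lemma, they are exactly the admissible $\gamma$ with $\alpha$ supported in $\{j_a\}\times I_a$ and $d_{j_a}=1$. For these $\gamma$ the vector $\beta$ is supported in $I_a$, so $\theta^\beta$ has been replaced by $\tau_{j_a}^{\beta_1+\dots+\beta_L}$. Comparing with \eqref{Vj}, we find that the coefficient of $t_a$ is $V^{j_a}_{I_a}(\zeta^a)$. Now (i) is Bessel's inequality for $H$.

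(ii) Let $I_1,\dots,I_p$ be the intervals of $\cP$ from left to right. For each integer $s$ with $1-p\le s\le L-1$, the pairs $(a+s,I_a)$ with $1\le a\le p$ and $1\le a+s\le L$ form a staircase. There are fewer than $2L$ values of $s$, and every pair $(j,I_a)$ belongs to one of these staircases. It only remains to add the inequalities given by (i).
\end{proof}

\section{Functionals on the polydisc algebra}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{quant}]
It suffices to treat $n=6$. For larger $n$ we keep the same polynomials and apply the functionals to $f(z_1,\dots,z_6,0,\dots,0)$.

Let $q\ge2$ be the largest integer with $q^{2^q}\le N$. Then
$$\log\log N\le(q+1)\log2+\log\log(q+1)\le2q.$$
Put $m=2^q$ and let $L$ be a multiple of $q^m$ with $N\le L\le2N$. We use the notation of Section~\ref{six} for this $L$.

For $f\in H^\infty(\D^6)$ set $c_{jl}(f)=c_l(V^j)$. By \eqref{Vj}, $c_{jl}$ is a finite linear combination of Taylor coefficients. Proposition~\ref{blocks}\,(ii) shows that \eqref{hyp} holds with $M=L$ and $K^2=2L\|f\|_\infty^2$. So Proposition~\ref{multi} gives
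\begin{equation}\label{sumc}
\sum_{j,l=1}^L|c_{jl}(f)|\le12L\Big(\frac{2L}q\Big)^{1/2}\|f\|_\infty.
\end{equation}

We now define the polynomials. For $|r|<L$, let $\gamma_{jlr}\in\Gamma$ be the exponent of the monomial $\xi_{jl}\theta_l^r$. We have
$$\Lambda_1(\gamma_{jlr})=B^{2l-1}(B+r),\qquad\Lambda_2(\gamma_{jlr})=B^{2l-1}(B-r),$$
$$\Lambda_3(\gamma_{jlr})=Q^{2j-1}(Q-B^{2l}).$$
These numbers are positive, and $\gamma_{jlr}^*$ is an exponent of the same form. Hence $\gamma_{jlr}$ is admissible, and
$$f_l(z)=\sum_{j=1}^L\sum_{|r|<L}\frac1L\Big(1-\frac{|r|}L\Big)\tau_j^{-r}\,z^{\Lambda(\gamma_{jlr})},\qquad1\le l\le L,$$
is an analytic polynomial. For $z\in\T^6$, the number $f_l(z)$ is the value of $\sum_j\xi_{jl}\,p_j(\theta_l)$ at the point with coordinates $\omega_\nu=z^{\Lambda(e_\nu)}$. Thus $\|f_l\|_\infty\le1$, by \eqref{partition}.

From \eqref{inj} and \eqref{Vj} we get $c_{jk}(f_l)=\kappa_0\delta_{kl}$ for every $j$, where
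$$\kappa_0=\Big(1-\frac1{2L}\Big)\sum_{|r|<L}\frac1L\Big(1-\frac{|r|}L\Big)\Big(1-\frac{|r|}{2L}\Big)\ge\frac14.$$
Define $x_l=(\kappa_0L)^{-1}\sum_{j=1}^Lc_{jl}$. Then $x_k(f_l)=\delta_{kl}$ and, by \eqref{sumc},
$$\sum_{l=1}^N|x_l(f)|\le48\Big(\frac{2L}q\Big)^{1/2}\|f\|_\infty\le96\sqrt2\,\Big(\frac N{\log\log N}\Big)^{1/2}\|f\|_\infty.$$
Since $96\sqrt2<140$, the proof is complete.
\end{proof}

In the remaining proofs we write $\delta_N=140(\log\log N)^{-1/2}$. We also fix integers $N_s$ with $\delta_{N_s}\le4^{-s}$, $s\ge1$, and denote by $f^s_l$ and $x^s_l$ the polynomials and functionals of Theorem~\ref{quant} for $N=N_s$.

\begin{proof}[Proof of Theorem~\ref{main}]
The functionals $x_l$ belong to each of the three spaces $X$. In any of them,
\begin{equation}\label{uncond}
\|x_l\|\ge1,\qquad\sup_{|c_l|\le1}\Big\|\sum_{l=1}^Nc_lx_l\Big\|\le\delta_N\sqrt N.
\end{equation}

(i) Consider the vectors $y^s_l=2^sN_s^{-1/2}x^s_l$, for $s\ge1$ and $1\le l\le N_s$. By \eqref{uncond}, $\|\sum_lc_ly^s_l\|\le2^{-s}$ whenever $|c_l|\le1$. Hence $\sum_{s,l}y^s_l$ converges unconditionally, while $\sum_{s,l}\|y^s_l\|^2\ge\sum_s4^s=\infty$.

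(ii) The operator $v:X\to\ell^2$ given by
$$vx=N^{-1/2}\big(x(f_1),\dots,x(f_N),0,\dots\big)$$
has norm at most $1$, and $\sum_l\|vx_l\|=\sqrt N$. By \eqref{uncond}, $\pi_1(v)\ge1/\delta_N$. If $X$ satisfied Grothendieck's theorem, the closed graph theorem would give a bound for $\pi_1(v)$ independent of $N$. This is impossible, since $\delta_N\to0$.

(iii) The operator $u:A(\D^n)\to\ell^1$ given by $uf=(x_1(f),\dots,x_N(f),0,\dots)$ has norm at most $\delta_N\sqrt N$. Suppose that $u=ba$ is a factorization through a Hilbert space. By the orthogonality of the Rademacher functions,
$$N^2=\int_0^1\Big\|u\Big(\sum_lr_l(t)f_l\Big)\Big\|_{\ell^1}^2dt\le\|b\|^2\sum_l\|af_l\|^2\le N\|a\|^2\|b\|^2.$$
So $\|a\|\|b\|\ge\sqrt N\ge\|u\|/\delta_N$. The operators which factor through a Hilbert space form a Banach space under the norm $\inf\|a\|\|b\|$, and the closed graph theorem yields (iii).

(iv) Take $\tau_l$ and $p_l$ as in \eqref{partition}, with $N$ in place of $L$. The bilinear form
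$$\Phi(f,g)=\sum_{l=1}^Nx_l(f)\,g(\tau_l,0,\dots,0)$$
on $A(\D^n)\times A(\D^n)$ has norm at most $\delta_N\sqrt N$. The analytic polynomials $g_l(z)=z_1^Np_l(z_1)$ satisfy $\Phi(f_l,g_l)=1$, and $\sum_l|g_l|^2\le1$ on $\T^n$. By Theorem~\ref{GT}, every extension of $\Phi$ to $C(\T^n)\times C(\T^n)$ has norm at least $\sqrt N/K_G\ge\|\Phi\|/(K_G\delta_N)$. By the open mapping theorem, some bounded bilinear form has no bounded extension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{interp}]
Let $\{g_k\}$ be an enumeration of the polynomials $2^{-s}N_s^{-1/2}f^s_l$, for $s\ge1$ and $1\le l\le N_s$. Then $\sum\|g_k\|_\infty^2\le\sum_s4^{-s}<\infty$.

Suppose that $\Psi$ exists. Fix $s$, and let $\mu_l$ be the exponent $\lambda_k$ which corresponds to $f^s_l$. For $0<\rho<1$, \eqref{eq:quant} gives
$$2^{-s}N_s^{-1/2}\sum_{l=1}^{N_s}\rho^{\mu_l}=\int_\T\sum_{l=1}^{N_s}\overline w^{\,\mu_l}\,x^s_l\big(\Psi(\rho w,\cdot)\big)\,d\sigma(w)\le4^{-s}N_s^{1/2}\|\Psi\|_\infty.$$
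Letting $\rho\to1$, we obtain $\|\Psi\|_\infty\ge2^s$ for every $s$. This is a contradiction.
\end{proof}

\end{document}
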